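\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}

\title{The Parallel Postulate for Riemannian Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian plane in which the parallel postulate holds is flat. This answers a question of Burns and Knieper. The result follows from an integral inequality, which also shows that in a complete plane without conjugate points the probability that two random geodesics meet is the reciprocal of the asymptotic area ratio.
\end{abstract}

\maketitle

\section{Introduction.}\label{sec:intro}

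In \cite{CHLYZ}, Chen, Howard, Lutwak, Yang and Zhang obtained the planar Blaschke--Santal\'o and affine isoperimetric inequalities from an inequality for functions of one variable in which convexity plays no part. Their main tool was a one-parameter family of transforms, which preserves the quantity being estimated while moving mass toward or away from the zeros of a function. Here a loosely similar family appears in Riemannian geometry, where we show that the parallel postulate characterizes the Euclidean plane.

All surfaces below are smooth, connected and without boundary. A \emph{Riemannian plane} is a Riemannian surface diffeomorphic to $\R^2$. Geodesics are non-constant, maximally extended, and taken up to reparameterization. In Playfair's form, the \emph{parallel postulate} reads:
\begin{equation}\label{PP}
\begin{gathered}
\text{for every geodesic $\gamma$ and every point $x$ not on $\gamma$,}\\
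\text{exactly one geodesic through $x$ is disjoint from $\gamma$.}
\end{gathered}
\end{equation}
Burns and Knieper \cite{BK} asked whether a complete Riemannian plane satisfying \eqref{PP} must be flat; see also the problem list \cite{BM}. Completeness cannot be dropped, since \eqref{PP} holds in an open hemisphere. It also matters that the metric is Riemannian, since \eqref{PP} holds in every strictly convex normed plane.

A surface satisfying \eqref{PP} has no conjugate points, so the question belongs with the rigidity theorems of Hopf \cite{Hopf} for tori and of Green and Gulliver \cite{GrGu} for planes that are flat outside a compact set. Bangert and Emmerich \cite{BE} proved that, in a complete plane without conjugate points, the area $A(r)$ of the disc of radius $r$ about a fixed point satisfies
\begin{equation}\label{BE}
\begin{gathered}
\liminf_{r\to\infty}\frac{A(r)}{\pi r^2}\ge 1,\\
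\text{with equality only for the flat plane.}
\end{gathered}
\end{equation}
The question of Burns and Knieper is known to have a positive answer for planes that admit total curvature; see Ge, Guijarro and Sol\'orzano \cite{GGS}. A compact counterpart is due to Croke \cite{Croke}, who characterized the round hemisphere by the property that almost every pair of geodesics meets exactly once. To our knowledge the general case has remained open. The difficulty is that \eqref{PP} does not say how far away two geodesics meet, and so gives no evident bound on curvature or on area growth.

We answer the question with no additional hypothesis, and we determine all complete surfaces that satisfy \eqref{PP}. More generally, we show that the limit in \eqref{BE} always exists in $[1,\infty]$, and that its reciprocal is the probability that two random geodesics meet. Thus in a non-flat complete plane without conjugate points a positive proportion of all pairs of geodesics are disjoint. As in \cite{Croke}, we count intersecting pairs by the formulas of Crofton and Santal\'o. The new step is an upper bound for this count in terms of the lengths of concentric circles. The circles need not be convex.

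\section{The crossing inequality.}\label{sec:ineq}

Let $M$ be a complete Riemannian plane without conjugate points, and fix $p\in M$. Let $B_r$ and $S_r$ be the open disc and the circle of radius $r$ about $p$, and put
$$
A(r):=\operatorname{area}(B_r),\qquad
G(r):=\frac1{2\pi}\operatorname{length}(S_r).
$$
Let $\mu$ be the Liouville measure on the space of unoriented geodesics, normalized as in Section~\ref{sec:geod}, and let $F_a$ be the set of geodesics that meet $B_a$. The number
$$
P(a):=\frac{(\mu\times\mu)\{(\gamma,\gamma')\in F_a\times F_a:\
\gamma\cap\gamma'\neq\emptyset\}}{\mu(F_a)^2}
$$
is the probability that two geodesics chosen independently from $F_a$ meet somewhere in $M$. For $x>0$ let $\alpha(x):=\arcsin\min\{1,1/x\}$ and
\begin{equation}\label{jh}
j(x):=\frac4\pi-\frac x\pi\big(2\alpha(x)+\sin2\alpha(x)\big),\qquad
h(x):=\frac4\pi\big(1-x\alpha(x)\big).
\end{equation}

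\begin{mthm}[Crossing Inequality]\label{thm:main}
Suppose that

i) $M$ is a complete Riemannian plane, and

ii) $M$ has no conjugate points.

\noindent
Then for every $a>0$, with $\lambda=\mu(F_a)/2\pi$,
\begin{equation}\label{main}
\left|P(a)-\frac1\lambda\int_0^\infty j\Big(\frac{G(t)}\lambda\Big)\,dt\right|
\le\frac1\lambda\int_0^\infty h\Big(\frac{G(t)}\lambda\Big)\,dt .
\end{equation}
Moreover, the following limits exist and agree:
\begin{equation}\label{limit}
\lim_{a\to\infty}P(a)=\lim_{r\to\infty}\frac{\pi r^2}{A(r)} .
\end{equation}
Their common value is $1$ if and only if $M$ is isometric to the Euclidean plane.
\end{mthm}

\begin{rem}
Every value in $[0,1]$ occurs in \eqref{limit}. Indeed, a smooth metric $dt^2+G(t)^2d\theta^2$ with $G$ convex has no conjugate points, and if $G'(t)\to\kappa\in[1,\infty]$ as $t\to\infty$, then the value is $1/\kappa$.
\end{rem}

Section~\ref{sec:geod} contains the integral geometry that we need. In Section~\ref{sec:par} we deduce from Theorem~\ref{thm:main} the answer to the question of Burns and Knieper. The two integrals in \eqref{main} come from a family of rescalings of $G$, along which one is, up to sign, the derivative of the other. This family is studied in Section~\ref{sec:trans}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The proof does not use \eqref{BE}.

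\section{The space of geodesics.}\label{sec:geod}

In this section $M$ is as in Theorem~\ref{thm:main}. By the Cartan--Hadamard theorem, $\exp_x$ is a diffeomorphism for every $x\in M$. So every geodesic minimizes length between any two of its points, two distinct geodesics meet at most once, and each $S_t$ is a smooth simple closed curve. Since $S_t$ contains two points at distance $2t$, its length is at least $4t$. Hence $G$ is continuous and
\begin{equation}\label{G}
G(t)\ge\frac{2t}\pi\quad\text{for all }t>0,\qquad
\lim_{t\to0}\frac{G(t)}t=1 .
\end{equation}
By the Gauss lemma, $\int_Mf\,dA=\int_0^\infty\int_{S_t}f\,ds\,dt$, where $ds$ is arclength.

The geodesic flow acts freely and properly on the unit tangent bundle, so the unoriented geodesics form a connected smooth surface $\LL$. We describe a line in $T_xM$ by an angle $\beta\in\R/\pi\Z$. For $F\subset\LL$, let $F(x)\subset\R/\pi\Z$ be the set of directions at $x$ of those geodesics in $F$ that pass through $x$. The Liouville measure $\mu$ is a smooth positive measure on $\LL$ with the following two classical properties (see \cite[Chapter~19]{San}). For every non-negative Borel function $f$ on the bundle of tangent lines, \emph{Santal\'o's formula} holds:
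\begin{equation}\label{San}
\int_M\int_0^\pi f(x,\beta)\,d\beta\,dA=\int_\LL\int_\gamma f\,ds\,d\mu(\gamma).
\end{equation}
For every smooth embedded curve $\Gamma$ and every Borel set $F\subset\LL$, \emph{Crofton's formula} holds:
\begin{equation}\label{Cro}
\int_F\#(\gamma\cap\Gamma)\,d\mu(\gamma)=\int_\Gamma\int_{F(x)}|\cos\beta|\,d\beta\,ds ,
\end{equation}
where $\beta$ is measured from the normal to $\Gamma$.

\begin{pro}\label{homeo}
The function $a\mapsto\mu(F_a)$ is an increasing homeomorphism of $(0,\infty)$.
\end{pro}

\begin{proof}
Applying \eqref{Cro} to a diameter of $B_a$ and to $S_a$ gives
$$4a\le\mu(F_a)\le2\pi G(a).$$
So $\mu(F_a)$ is finite, and tends to $0$ and to $\infty$ with $a$. We have $F_a=\{q<a\}$, where $q(\gamma):=d(p,\gamma)$ is continuous on $\LL$. The geodesics with $q=a$ are tangent to $S_a$. They lie in a smooth one-parameter family and so form a null set, which proves continuity. Finally, $q$ is unbounded because $\mu(\LL)=\infty$. As $\LL$ is connected, each open set $\{a<q<a'\}$ with $0<a<a'$ is non-empty, and therefore has positive measure.
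\end{proof}

Fix $a>0$. If $x\in B_a$, then $F_a(x)$ is all of $\R/\pi\Z$. If $x\notin B_a$, then $F_a(x)$ is the image of the connected set $B_a$ under the continuous map that sends $y$ to the line spanned by $\exp_x^{-1}y$. In both cases $F_a(x)$ is an arc, possibly the whole circle. Denote its length by $2\phi(x)$, so that $0\le\phi\le\pi/2$. Since $F_a$ is open, $\phi$ is a Borel function.

\begin{pro}\label{angle}
Let $\mu(F_a)=2\pi\lambda$. Then $\phi=\pi/2$ on $B_a$, and
\begin{align}
\int_M(2\phi-\sin2\phi)\,dA&=2\pi^2\lambda^2P(a),\label{pairs}\\
\int_{B_r}\phi\,dA&\le2\pi\lambda r\qquad\text{for all }r>0,\label{time}\\
\int_{S_t}\sin\phi\,ds&\ge2\pi\lambda\qquad\ \,\text{for all }t\ge a.\label{flux}
\end{align}
\end{pro}

In the Euclidean plane, \eqref{pairs} is Crofton's identity for the visual angle.

\begin{proof}
Fix $\gamma'\in\LL$, and let $\beta'$ be its direction at the point $x\in\gamma'$. Any other geodesic meets $\gamma'$ at most once, so \eqref{Cro} gives
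$$
\mu\{\gamma\in F_a:\gamma\cap\gamma'\ne\emptyset\}
=\int_{\gamma'}\int_{F_a(x)}|\sin(\beta-\beta')|\,d\beta\,ds .
$$
Integrate over $\gamma'\in F_a$ and use \eqref{San} to get
$$
(2\pi\lambda)^2P(a)=\int_M\int_{F_a(x)}\int_{F_a(x)}|\sin(\beta-\beta')|\,d\beta\,d\beta'\,dA .
$$
Because $F_a(x)$ is an arc of length $2\phi\le\pi$, the inner double integral equals $2\int_0^{2\phi}(2\phi-u)\sin u\,du=2(2\phi-\sin2\phi)$. This proves \eqref{pairs}.

Geodesics minimize length and $B_r$ has diameter $2r$, so the total length of $\gamma\cap B_r$ is at most $2r$ for every $\gamma$. By \eqref{San},
$$
\int_{B_r}2\phi\,dA=\int_{F_a}\operatorname{length}(\gamma\cap B_r)\,d\mu\le2r\,\mu(F_a),
$$
which is \eqref{time}.

If $t\ge a$, every geodesic in $F_a$ meets $S_t$ at least twice. Among arcs of length $2\phi$, the integral of $|\cos\beta|$ is largest for $[-\phi,\phi]$, where it equals $2\sin\phi$. So \eqref{Cro} gives $2\mu(F_a)\le\int_{S_t}2\sin\phi\,ds$, which is \eqref{flux}.
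\end{proof}

\section{The parallel postulate for arbitrary complete surfaces.}\label{sec:par}

\begin{thm}\label{thm:par}
A complete Riemannian plane that satisfies \eqref{PP} is isometric to the Euclidean plane. More generally, a complete Riemannian surface satisfies \eqref{PP} if and only if it is the Euclidean plane, a flat cylinder, or a flat torus.
\end{thm}

To apply Theorem~\ref{thm:main} we need the following elementary fact, which uses only the existence of parallels.

\begin{pro}\label{noconj}
A complete surface that satisfies \eqref{PP} has no conjugate points, and none of its geodesics crosses itself transversally.
\end{pro}

\begin{proof}
Let $\gamma\colon\R\to M$ be a unit speed geodesic. Its image has area zero, so there are points $x_k\to\gamma(0)$ that are not on $\gamma$. Let $\gamma_k$ be a unit speed geodesic that misses $\gamma$, with $\gamma_k(0)=x_k$. After passing to a subsequence, $\gamma_k$ converges to a geodesic through $\gamma(0)$. Transversal intersections persist under small perturbations, so this limit is tangent to every branch of $\gamma$ through $\gamma(0)$. As the origin of the parameter was arbitrary, the second assertion follows. Reversing the $\gamma_k$ if necessary, we also have $\gamma_k\to\gamma$ smoothly on compact intervals.

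Fix $T>0$, and let $\nu$ be a parallel unit normal field along $\gamma$. The map $(t,y)\mapsto\exp_{\gamma(t)}(y\nu(t))$ immerses a thin strip around $[-T-1,T+1]\times\{0\}$, and we give this strip the induced metric. For large $k$, a piece of $\gamma_k$ lifts to a graph $y=y_k(t)$, $|t|\le T$. The function $y_k$ has no zeros, and $y_k\to0$ in $C^1$.

The equation of geodesic graphs has the form $y''=\Phi(t,y,y')$ with $\Phi(t,0,0)=0$. Its linearization at $y=0$ is the Jacobi equation $y''+Ky=0$, where $K$ is the Gauss curvature along $\gamma$. Hence $y_k''=b_ky_k+c_ky_k'$, with $b_k\to-K$ and $c_k\to0$ uniformly. A subsequence of $y_k/(|y_k(0)|+|y_k'(0)|)$ therefore converges to a non-trivial solution of the Jacobi equation that does not change sign. The zeros of a non-trivial solution are simple, so this one has none in $(-T,T)$. By Sturm's separation theorem, no two points of $(-T,T)$ are conjugate.
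\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
Let $M$ be complete and satisfy \eqref{PP}. By Proposition~\ref{noconj} it has no conjugate points, so its universal cover $\tilde M$ is a plane.

Suppose first that $M=\tilde M$. Fix $\gamma\in\LL$, and let $N$ be the set of geodesics disjoint from $\gamma$. This is a Borel set, since $N\cup\{\gamma\}$ is closed. By \eqref{PP}, each $N(x)$ contains at most one direction. If $f(x,\cdot)$ is the indicator function of $N(x)$, then the left side of \eqref{San} vanishes, and so $\mu(N)=0$. By Fubini's theorem, $P(a)=1$ for all $a$. Theorem~\ref{thm:main} now shows that $M$ is the Euclidean plane.

For the remaining case we use a second theorem of Bangert and Emmerich \cite{BE}: a complete cylinder without conjugate points is flat if the length of the shortest non-contractible loop at $x$ is $o(d(x_0,x))$ as $d(x_0,x)\to\infty$.

Let $\tau$ be a non-trivial deck transformation, and let $\delta(x):=d(x,\tau x)$. This is a smooth positive function on $\tilde M$. The segment from $x$ to $\tau x$ projects to a geodesic loop $\sigma\colon[0,\delta]\to M$, and Proposition~\ref{noconj} gives $\sigma'(\delta)=\pm\sigma'(0)$. The minus sign would force $\sigma(\delta-t)=\sigma(t)$, and hence $\sigma'(\delta/2)=0$. So $\sigma$ is a closed geodesic. It follows that $\tau$ has infinite order and, by the first variation formula, that $\delta$ is constant.

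Thus $\tilde M/\langle\tau^2\rangle$ is a complete cylinder without conjugate points that has a non-contractible loop of length $2\delta$ at every point. It is therefore flat, and $\tilde M$ is the Euclidean plane. A Euclidean isometry with constant displacement is a translation, so $M$ is a flat cylinder or a flat torus.

Conversely, let $M$ be the quotient of the Euclidean plane by a discrete group of translations. The geodesics with a given direction partition $M$, while two geodesics with different directions meet because their lifts do. Hence \eqref{PP} holds.
\end{proof}

\section{A family of rescalings.}\label{sec:trans}

Let $\GG$ be the set of all continuous functions on $(0,\infty)$ that satisfy \eqref{G}. For $\lambda>0$ define
$$
(T_\lambda G)(t):=\frac{G(\lambda t)}\lambda .
$$
These transforms map $\GG$ to itself, satisfy $T_sT_\lambda=T_{s\lambda}$, and fix the function $G(t)=t$. Direct computation from \eqref{jh} gives
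\begin{equation}\label{jprop}
j(x)=\frac4\pi\int_0^1\Big(1-\sqrt{(1-s^2/x^2)_+}\,\Big)\,ds>0,\qquad
(xj(x))'=h(x).
\end{equation}
Both $j$ and $h$ extend continuously to $[0,\infty)$, and
\begin{equation}\label{decay}
j(x)+|h(x)|\le\frac C{1+x^2}.
\end{equation}
Here and below $C$ denotes an absolute constant. For $G\in\GG$ set
\begin{gather*}
J(G):=\int_0^\infty j(G(t))\,dt,\qquad H(G):=\int_0^\infty h(G(t))\,dt,\\
Q(G):=2\int_0^\infty(1-G(t))_+\,dt .
\end{gather*}
By \eqref{G} and \eqref{decay}, all three integrands are at most $C/(1+t^2)$ in absolute value, uniformly over $\GG$. When $G$ is fixed, we write $J_\lambda$, $H_\lambda$, $Q_\lambda$ for the values of these functionals at $T_\lambda G$. In this notation \eqref{main} reads $|P(a)-J_\lambda|\le H_\lambda$.

\begin{lem}\label{lem:T}
Let $G\in\GG$. Then

(i) $J_\lambda\to1$ as $\lambda\to0$.

(ii) $H_\lambda$ is a bounded, uniformly continuous function of $\log\lambda$, and
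\begin{equation}\label{deriv}
\lambda\,\frac{dJ_\lambda}{d\lambda}=-H_\lambda .
\end{equation}

(iii) With the positive integrable weight $w(s):=(s^2-1)^{-1/2}-s^{-1}$ on $(1,\infty)$,
\begin{equation}\label{abel}
Q_\lambda=J_\lambda+\int_1^\infty w(s)H_{s\lambda}\,ds .
\end{equation}
\end{lem}

\begin{proof}
(i) As $\lambda\to0$ we have $(T_\lambda G)(t)\to t$, so $J_\lambda\to\int_0^\infty j(x)\,dx$ by dominated convergence. Since
$$
\int_0^\infty\Big(1-\sqrt{(1-s^2/x^2)_+}\,\Big)\,dx=\frac{\pi s}2,
$$
this limit equals $1$ by \eqref{jprop}.

(ii) Boundedness is clear. For $U\in\GG$ and $\frac12\le s\le2$,
$$
H(T_sU)-H(U)=\int_0^\infty\Big[\frac1s\,h\Big(\frac{U(t)}s\Big)-h(U(t))\Big]\,dt .
$$
In absolute value the integrand is at most $C/(1+t^2)$. It is also at most $\sup_x|s^{-1}h(x/s)-h(x)|$, which tends to $0$ as $s\to1$. So the integral tends to $0$ uniformly in $U$, and the choice $U=T_\lambda G$ gives the uniform continuity. By \eqref{jprop},
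$$
\lambda\frac\partial{\partial\lambda}\Big[\frac1\lambda\,j\Big(\frac x\lambda\Big)\Big]
=-\frac1\lambda\,h\Big(\frac x\lambda\Big).
$$
Put $x=G(t)$ and integrate in $t$ to get \eqref{deriv}. Differentiation under the integral is justified by \eqref{G} and \eqref{decay}.

(iii) This is a form of Abel inversion. We first show that
\begin{equation}\label{I}
I(x):=\int_1^\infty\frac{\alpha(x/s)}{s^2\sqrt{s^2-1}}\,ds=\frac\pi2\min\Big\{1,\frac1x\Big\}.
\end{equation}
A primitive of $s^{-2}(s^2-1)^{-1/2}$ is $\sqrt{s^2-1}/s$. If $x\le1$, then $\alpha(x/s)=\pi/2$ and \eqref{I} follows. If $x>1$, integration by parts and the substitution $u=s^2$ give
\begin{align*}
I(x)&=\frac\pi2-\int_1^x\frac{\sqrt{s^2-1}}{s\sqrt{x^2-s^2}}\,ds\\
&=\frac\pi2-\frac12\int_1^{x^2}\frac{(1-u^{-1})\,du}{\sqrt{(u-1)(x^2-u)}}
=\frac\pi2-\frac12\Big(\pi-\frac\pi x\Big)=\frac\pi{2x}.
\end{align*}
From \eqref{I} and \eqref{jprop} we obtain, respectively,
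\begin{align*}
\int_1^\infty\frac{h(x/s)}{s\sqrt{s^2-1}}\,ds&=\frac4\pi\Big(\frac\pi2-xI(x)\Big)=2(1-x)_+,\\
\int_1^\infty\frac{h(x/s)}{s^2}\,ds&=\frac1x\int_0^xh(u)\,du=j(x).
\end{align*}
Subtracting,
$$
2(1-x)_+=j(x)+\int_1^\infty w(s)\,\frac1s\,h\Big(\frac xs\Big)\,ds .
$$
Now put $x=(T_\lambda G)(t)$ and integrate in $t$. Fubini's theorem applies because $\int_0^\infty|h(T_{s\lambda}G)|\,dt\le C$ for all $s$.
\end{proof}

\begin{rem}\label{rem:scale}
Replacing the metric $g$ of $M$ by $\lambda^{-2}g$ replaces $G$ by $T_\lambda G$ and $\mu$ by $\mu/\lambda$. The disc $B_a$ then has radius $a/\lambda$, while the set of geodesics that meet it, and their crossing probability, are unchanged. For comparison, if a function on the half circle is written as $U(\tan\theta)\cos\theta$, then the transforms of \cite{CHLYZ} become the rescalings $U(t)\mapsto\lambda U(\lambda^{-2}t)$. Ours carry a different weight, but they concentrate mass in a similar way: as $\lambda\to0$, the measure $\lambda^{-1}j(G(t)/\lambda)\,dt$ concentrates at $t=0$, the only zero of $G$.
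\end{rem}

\section{Proof of the crossing inequality.}\label{sec:proof}

\subsection{Two lemmas.}
Let $M$ be as in Theorem~\ref{thm:main}, and let $\phi$ be the function associated with $B_a$ in Section~\ref{sec:geod}. For $0\le u\le\pi/2$ put
$$
\Lambda_0(u):=u,\qquad\Lambda_-(u):=2u-\sin2u,\qquad\Lambda_+(u):=6u+\sin2u .
$$

\begin{lem}\label{lem:jensen}
Suppose $\mu(F_a)=2\pi$. If $\Lambda$ is any of $\Lambda_0$, $\Lambda_-$, $\Lambda_+$, then for all $t>0$
\begin{equation}\label{jensen}
\int_{S_t}\Lambda(\phi)\,ds\ge2\pi\,G(t)\,\Lambda\big(\alpha(G(t))\big).
\end{equation}
\end{lem}

\begin{lem}\label{lem:area}
For all $r,\lambda>0$,
\begin{equation}\label{lower}
\frac{A(r)}\pi\ge2r\lambda-\lambda^2Q_\lambda .
\end{equation}
If $\mu(F_a)=2\pi\lambda$, then also
\begin{equation}\label{upper}
\frac{A(a)}\pi\le2a\lambda-\lambda^2\Big(Q_\lambda-\frac\pi2H_\lambda\Big).
\end{equation}
\end{lem}

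\begin{proof}[Proof of Lemma~\ref{lem:jensen}]
The derivatives of $\Lambda_0$, $\Lambda_-$, $\Lambda_+$ with respect to $\sin u$ are
$$
\frac1{\cos u},\qquad\frac{4\sin^2u}{\cos u},\qquad4\Big(\cos u+\frac1{\cos u}\Big).
$$
Each is positive and increasing on $(0,\pi/2)$. So $\Lambda(u)$ is a continuous, increasing, convex function of $\sin u\in[0,1]$. By Proposition~\ref{angle}, the mean of $\sin\phi$ over $S_t$ is $1$ for $t<a$, and is at least $1/G(t)$ for $t\ge a$. In both cases it is at least $\sin\alpha(G(t))$. Jensen's inequality gives \eqref{jensen}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:area}]
We have $A(r)=2\pi\int_0^rG\,dt$ and $\lambda^2Q_\lambda=2\int_0^\infty(\lambda-G)_+\,dt$. So \eqref{lower} follows by integrating $G\ge\lambda-(\lambda-G)_+$ over $(0,r)$.

For \eqref{upper} we may assume $\lambda=1$, by Remark~\ref{rem:scale}. Let $r>a$. In \eqref{time}, use $\phi=\pi/2$ on $B_a$, and use \eqref{jensen} with $\Lambda=\Lambda_0$ on the rest of $B_r$. This gives
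$$
\int_0^a\frac\pi2\,G\,dt+\int_a^rG\,\alpha(G)\,dt\le r .
$$
Subtract $\int_0^rG\,\alpha(G)\,dt$ from both sides and let $r\to\infty$ to get
$$
\int_0^aG\,\Big(\frac\pi2-\alpha(G)\Big)\,dt\le\frac\pi4H(G).
$$
Since $x(\pi/2-\alpha(x))\ge x(1-\sin\alpha(x))=(x-1)_+$, it follows that $\int_0^a(G-1)_+\,dt\le\frac\pi4H(G)$. Also $G\ge1$ on $[a,\infty)$ by \eqref{flux}, so $2\int_0^a(1-G)_+\,dt=Q(G)$. Therefore
$$
\frac{A(a)}\pi=2\int_0^a\big[1-(1-G)_++(G-1)_+\big]\,dt\le2a-Q(G)+\frac\pi2H(G),
$$
as claimed.
\end{proof}

\subsection{Plan of the proof.}
By \eqref{pairs}, the crossing probability is a multiple of $\int_M\Lambda_-(\phi)\,dA$, and Lemma~\ref{lem:jensen} bounds this integral from below. The parallel postulate calls for a bound from above, and $\phi$ may be very unevenly distributed on each circle. The point is the identity
\begin{equation}\label{split}
\Lambda_-(\phi)=8\phi-\Lambda_+(\phi).
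\end{equation}
The first term on the right is controlled by \eqref{time}, and Jensen's inequality goes in the required direction for the second. This yields \eqref{main}.

We then vary $\lambda$. Inequality \eqref{main} forces $H_\lambda\ge0$, so $J_\lambda$ decreases from its initial value $1$. As $J_\lambda$ stays positive, the error term $H_\lambda$ must die out at infinity, and \eqref{limit} follows. If the limit is $1$, then $J_\lambda$ is constant and every disc has its Euclidean area.

\subsection{The proof.}
{\bf Part I.} We prove \eqref{main}. By Remark~\ref{rem:scale} we may assume $\lambda=1$. The definitions \eqref{jh} give
$$
\pi\big(j(x)-h(x)\big)=x\Lambda_-(\alpha(x)),\qquad
\pi\big(j(x)+h(x)\big)=8-x\Lambda_+(\alpha(x)).
$$
By \eqref{pairs} and \eqref{jensen},
$$
2\pi^2P(a)=\int_M\Lambda_-(\phi)\,dA\ge2\pi\int_0^\infty G\,\Lambda_-(\alpha(G))\,dt
=2\pi^2\big(J(G)-H(G)\big).
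$$
In the other direction, \eqref{split}, \eqref{time} and \eqref{jensen} show that for every $r>0$
\begin{align*}
\int_{B_r}\Lambda_-(\phi)\,dA&=8\int_{B_r}\phi\,dA-\int_{B_r}\Lambda_+(\phi)\,dA\\
&\le16\pi r-2\pi\int_0^rG\,\Lambda_+(\alpha(G))\,dt\\
&=2\pi^2\int_0^r\big(j(G)+h(G)\big)\,dt .
\end{align*}
Letting $r\to\infty$ and using \eqref{pairs} again, we get $P(a)\le J(G)+H(G)$. This proves \eqref{main}.

\medskip
{\bf Part II.} We prove \eqref{limit}. By Proposition~\ref{homeo}, every $\lambda>0$ equals $\mu(F_a)/2\pi$ for exactly one $a$, and $a\to\infty$ if and only if $\lambda\to\infty$. So \eqref{main} shows that $H_\lambda\ge0$ for all $\lambda$. By Lemma~\ref{lem:T}, the positive function $J_\lambda$ is non-increasing, it has a limit $J_\infty\in[0,1]$ as $\lambda\to\infty$, and
\begin{equation}\label{total}
\int_0^\infty H_\lambda\,\frac{d\lambda}\lambda=1-J_\infty .
\end{equation}
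A non-negative, integrable, uniformly continuous function on $\R$ tends to zero at infinity. Hence $H_\lambda\to0$ as $\lambda\to\infty$. Now \eqref{main} gives $P(a)\to J_\infty$, and \eqref{abel} with dominated convergence gives $Q_\lambda\to J_\infty$.

Taking $\lambda=br$ in \eqref{lower}, with $b>0$ fixed, we find
$$
\liminf_{r\to\infty}\frac{A(r)}{\pi r^2}\ge2b-b^2J_\infty .
$$
The supremum of the right side over $b$ is $1/J_\infty$. If $J_\infty=0$ this is infinite, and \eqref{limit} is proved. If $J_\infty>0$, then $Q_\lambda-\frac\pi2H_\lambda$ is positive for large $\lambda$. The inequality $2a\lambda-\lambda^2m\le a^2/m$, valid for $m>0$, then turns \eqref{upper} into
\begin{equation}\label{upper2}
\frac{A(a)}{\pi a^2}\le\frac1{Q_\lambda-\frac\pi2H_\lambda}.
\end{equation}
The right side tends to $1/J_\infty$, so \eqref{limit} holds in this case too.

\medskip
{\bf Part III.} In the Euclidean plane the limits in \eqref{limit} equal $1$. Conversely, suppose $J_\infty=1$. Then \eqref{total} gives $H_\lambda\equiv0$, so that $J_\lambda\equiv1$ and, by \eqref{abel}, $Q_\lambda\equiv1$. Inequality \eqref{lower} with $\lambda=r$ gives $A(r)\ge\pi r^2$. Inequality \eqref{upper2}, now valid for every $a$, gives the reverse. So $A(r)=\pi r^2$ for all $r$. Comparing with the expansion
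$$
A(r)=\pi r^2-\frac\pi{12}K(p)\,r^4+o(r^4)\qquad(r\to0),
$$
we conclude that $K(p)=0$.

By the triangle inequality, the right side of \eqref{limit} does not depend on the center $p$. The same argument therefore applies at every point, and $K\equiv0$. Being complete and simply connected, $M$ is the Euclidean plane. \qed

\end{document}
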